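\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ep}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}

\title{The semiclassical limit of the focusing nonlinear Schr\"odinger equation
for all times, for soliton ensembles and step data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\psi_\ep$ solve the focusing nonlinear Schr\"odinger equation
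$$
i\ep\psi_t+\frac{\ep^2}{2}\psi_{xx}+|\psi|^2\psi=0 .
$$
We prove that $|\psi_\ep|^2$ has a weak limit as $\ep\to0$ at every real time in two
cases. The first is that of soliton ensembles with entire spectral data, which contains
$\psi_\ep(x,0)=\sech x$, $\ep=1/N$. The second is that of compactly supported step data,
which contains the square barrier. No assumption is made on the caustics, on the genus,
or on the existence of a steepest descent contour. The limit is determined by an obstacle
problem for subharmonic functions. This gives, for these data, a focusing counterpart of
the Lax--Levermore theorem.
\end{abstract}

\section{Introduction}

Let $\ep>0$ and consider the focusing nonlinear Schr\"odinger equation on the line,
\begin{equation}\label{NLS}
i\ep\psi_t+\frac{\ep^2}{2}\psi_{xx}+|\psi|^2\psi=0 .
\end{equation}
The semiclassical problem asks for the behavior of the solution when $\ep\to0$ while the
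initial density and velocity are kept fixed. Oscillations of wavelength $O(\ep)$ appear in
finite time, so the density $|\psi|^2$ can only be expected to converge weakly.

For the Korteweg--de Vries equation, Lax and Levermore \cite{LL} proved that a weak limit
exists for all times and characterized it by a convex variational problem. Their method was
carried over to the defocusing Schr\"odinger equation in \cite{JLM}, and to the odd flows of
the focusing hierarchy in \cite{EJLM}. It locates the largest term in a sum of positive
terms. For the even flows, of which \eqref{NLS} is the first, the terms have rapidly varying
phases and the method fails. The modulation equations of \eqref{NLS} are moreover elliptic,
so it is not clear beforehand that a limit exists after the first breaking.

For analytic data there is a limit for short times \cite{Ger}. Kamvissis, McLaughlin and
Miller \cite{KMM} obtained pointwise asymptotics for reflectionless solutions, called
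soliton ensembles, at those $(x,t)$ where a suitable complex phase function exists.
Kamvissis and Rakhmanov \cite{KR} solved the associated max--min problem and proved the
regularity of its solution under a condition on the way in which the contour meets the
segment of eigenvalues; see \cite{Kam} for a proposal to continue the contour to further
sheets. Lyng and Miller \cite{LM} showed that for $\sech x$ a second caustic arises from the
discreteness of the spectrum, by a new mechanism which requires several interpolants of the
spectral data. All times were reached in \cite{TVZ} for a special family without solitons,
and the neighborhood of the first breaking point was described in \cite{BT}. For the square
barrier, Jenkins and McLaughlin \cite{JM} treated the regions of genus zero and one. The
subsequent cascade of regions of increasing genus was studied in \cite{EKT} by modulation
theory and numerically. To our knowledge, unconditional convergence for all times has
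remained open both for $\sech x$ and for the barrier.

The purpose of this paper is to prove it. We take our main tool from the work of
Borrego-Morell \cite{BM} on eigenpolynomials of differential operators. There a Riccati
equation and a theorem of Sibuya \cite{Sib} provide a basis of exponential solutions in a
small full disk. Potential theory selects the dominant solution, and the disks are then
patched together, so that the Stokes geometry is never needed. We apply this scheme to an
auxiliary differential system of arbitrarily large order. It yields a maximum principle
which shows that all subsequences have the same limit.

\subsection{Notation and statement of the results}

We write $\DD$ for the unit disk, $\CC_+$ for the upper half-plane, $e_1,e_2$ for the
standard basis of the plane, and $v\wedge w$ for the determinant with columns $v,w$. We put
$f^*(\lambda)=\overline{f(\bar\lambda)}$, entry by entry, and denote the adjoint of a matrix
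by $\dagger$. The constant $-\infty$ is counted as subharmonic.

Equation \eqref{NLS} is the compatibility condition of
\begin{equation}\label{Lax}
\ep\Psi_x=U\Psi,\quad
U=\begin{pmatrix}-i\lambda&\psi\\-\bar\psi&i\lambda\end{pmatrix},\qquad
\ep\Psi_t=\left[\lambda U+\frac i2
\begin{pmatrix}|\psi|^2&\ep\psi_x\\ \ep\bar\psi_x&-|\psi|^2\end{pmatrix}\right]\Psi .
\end{equation}
If $\Psi$ solves \eqref{Lax}, so does $\sigma\Psi^*$, where
$\sigma=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Put
$\theta=\lambda x+\lambda^2t$. For a solution $\psi$ of Schwartz class and
$\Im\lambda\ge0$, the Jost solutions $\Psi^\pm$ are the column solutions of \eqref{Lax} with
$$
\mu^-=e^{i\theta/\ep}\Psi^-\to e_1\quad(x\to-\infty),\qquad
\mu^+=e^{-i\theta/\ep}\Psi^+\to e_2\quad(x\to+\infty).
$$
They are holomorphic in $\CC_+$ and smooth up to $\RR$, and
$a(\lambda)=\Psi^-\wedge\Psi^+$ does not depend on $(x,t)$. For these and the other standard
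facts of scattering theory used below, see \cite{FT}. We consider two kinds of families
$\psi_\ep$.

\begin{itemize}
\item[(S)] \emph{Soliton ensembles.} Let $S,\Xi$ be entire functions with $S(0)=\Xi(0)=0$.
Suppose that $S$ is real on $\RR$ and that $S'>0$ on an interval $(0,s_*)$. For $N\ge1$ put
$\ep=S(s_*)/N$ and define $s_k\in(0,s_*)$ by $S(s_k)=(k-\frac12)\ep$, $1\le k\le N$. Then
$\psi_\ep$ is the reflectionless solution with eigenvalues $is_k$ such that
\begin{equation}\label{gammak}
\Psi^-=(-1)^ke^{\Xi(s_k)/\ep}\,\Psi^+\quad\text{at }\lambda=is_k .
\end{equation}

\item[(P)] \emph{Step data.} Let $0=x_0<\dots<x_J$, $\beta_j\in\CC$ and $\kappa_j\in\RR$,
with $\kappa_j=0$ if $\beta_j=0$. Let $\Phi$ be continuous, with $\Phi(0)=0$ and
$\Phi'=\kappa_j$ on $(x_{j-1},x_j)$. For every $\ep>0$, $\psi_\ep$ is the global $L^2$
solution \cite{Tsu} whose initial value is $\beta_je^{i\Phi(x)/\ep}$ on $(x_{j-1},x_j)$ and
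$0$ outside $[0,x_J]$.
\end{itemize}

\begin{theorem}\label{Main}
Let $\psi_\ep$ be a family of type \textup{(S)} or \textup{(P)}, and put
$m_\ep(x,t)=\int_{-\infty}^x|\psi_\ep(x',t)|^2dx'$. There is
$m\in C(\RR_t;L^1_{\rm loc}(\RR_x))$ such that $m_\ep(\cdot,t)\to m(\cdot,t)$ in
$L^1_{\rm loc}$ as $\ep\to0$, uniformly for $t$ in compact subsets of $\RR$. Moreover:
\begin{itemize}
\item[a)] the measures $\rho_t=\partial_xm(\cdot,t)$ satisfy
$\int f|\psi_\ep(x,t)|^2dx\to\int f\,d\rho_t$ for every $f\in C_c(\RR)$, locally uniformly in
$t$, and the momentum density $-\partial_tm_\ep$ converges to $-\partial_tm$ in the sense of
distributions;
\item[b)] the total mass of $\rho_t$ does not depend on $t$;
\item[c)] $m$ is given by formula \eqref{formula} below, in terms of the largest solution of
an obstacle problem which does not contain $\ep$.
\end{itemize}
\end{theorem}

For smooth solutions, $-\partial_tm_\ep=\ep\Im(\bar\psi_\ep\partial_x\psi_\ep)$. The theorem
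concerns weak limits only. It does not describe the oscillations themselves.

\subsection{Overview of the proof and structure of the paper}

Fix $(x,t)$. The Jost solutions can be written as $F_\ep(\lambda)v$, up to scalar factors,
where $F_\ep$ is an entire matrix and the entries of $v$ are sums of exponentials
$e^{\phi(\lambda)/\ep}$. Along a subsequence, $\ep\log|F_\ep v|$ has a limit $u(v;\lambda)$
for every vector $v$ of this kind. The limit is subharmonic in $\lambda$, and as a function
of $v$ it is the logarithm of a non-Archimedean norm. The central fact is that the
determinant of such a family of norms is again subharmonic. We apply it to the maximum of
two subsequential limits. The maximum principle then forces them to coincide.

Section \ref{Loc} constructs the local exponential solutions (Proposition \ref{WKB}).
Section \ref{Det} proves the subharmonicity of the determinant, first for constant and then
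for exponential coefficients, and deduces a convergence criterion (Proposition \ref{Crit}).
Section \ref{Lim} verifies the criterion for (S) and (P) and proves Theorem \ref{Main}.
Section \ref{App} contains applications.

Several other ideas are borrowed. The passage from a WKB problem to non-Archimedean norms by
means of an ultrafilter is that of Katzarkov, Noll, Pandit and Simpson \cite{KNPS}, and Lemma
\ref{Dir} is modeled on the comparison of harmonic maps into buildings \cite{GS}. The
Dirichlet problem for Hermitian norms in a disk is solved by factorization as in
\cite{CS,Don}. In dimension two, Proposition \ref{Const} is essentially the potential
theoretic second main theorem of Eremenko and Sodin \cite{ES}; see also \cite{EFS}. The
reduction from exponential to constant coefficients adapts the device of Steinmetz
\cite{Ste} for moving targets. It is this reduction that makes all dimensions necessary.

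We shall use two classical theorems. The first applies because a Lipschitz function has an
absolutely convergent Fourier series.

\begin{theorem}[\cite{WM,GK}]\label{Fact}
Let $W$ be a Lipschitz function on $\partial\DD$ whose values are positive definite
$d\times d$ matrices. There is a continuous $A:\overline\DD\to GL_d(\CC)$, holomorphic in
$\DD$, with $A^\dagger A=W$ on $\partial\DD$.
\end{theorem}

\begin{theorem}[{\cite[Th.~4.1.9]{Hor}}]\label{Comp}
A sequence of subharmonic functions on a domain which is locally uniformly bounded above
either tends to $-\infty$ locally uniformly, or has a subsequence converging in
$L^1_{\rm loc}$ to a subharmonic function.
\end{theorem}

\section{The existence of local exponential solutions}\label{Loc}

Let $K$ be a field and $\ell:K\to[-\infty,\infty)$ the logarithm of a non-Archimedean
absolute value. We call $\ell$ \emph{trivial} if it vanishes on $K\setminus\{0\}$. For a
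vector $v$, let $\ell(v)$ be the maximum of $\ell$ over its coordinates. A \emph{gauge} on
$K^d$ is a function $u:K^d\to[-\infty,\infty)$ with
$$
u(cv)=\ell(c)+u(v),\qquad u(v+w)\le\max(u(v),u(w)).
$$
It is \emph{finite} if $u(v)>-\infty$ for $v\ne0$. A basis $(v_j)$ is \emph{adapted} to $u$
if $u(\sum c_jv_j)=\max_j(\ell(c_j)+u(v_j))$ for all $c_j\in K$. We define
\begin{equation}\label{defdet}
\det u=\inf\Big[\sum_{j=1}^du(v_j)-\ell(\det(v_1,\dots,v_d))\Big],
\end{equation}
the infimum being taken over all bases. This is increasing in $u$, and
$\det(u+C)=\det u+dC$. If $\ell$ is trivial, the last term vanishes and \eqref{defdet} makes
sense on any finite dimensional space.

\begin{lemma}\label{Gauge}
\begin{itemize}
\item[a)] The infimum \eqref{defdet} is attained at every adapted basis.
\item[b)] If $u\le u'$ and $\det u>-\infty$, then $u'\le u+\det u'-\det u$.
\item[c)] If $\ell$ is trivial, every gauge has an adapted basis. If $u,u'$ are finite gauges
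on $V$ with $|u-u'|\le C$, and $V'\subset V$ is a subspace, then
$$
\big|(\det u-\det u')-(\det u|_{V'}-\det u'|_{V'})\big|\le C\dim V/V' .
$$
\item[d)] Let $\ell$ be trivial on a subfield $\kk\subset K$ and let $u$ be a gauge on
$\kk^d$. Extend $u$ to a gauge $u_K$ on $K^d$ by requiring an adapted basis to remain
adapted. For each $v\in K^d$ there are finitely many $c_i\in K$ and $w_i\in\kk^d$,
independent of $u$, such that
\begin{equation}\label{base}
u_K(v)=\max_i\,(\ell(c_i)+u(w_i)).
\end{equation}
In particular $u_K$ is well defined, $\det u_K=\det u$, and $u\mapsto u_K$ preserves
inequalities and maxima.
\end{itemize}
\end{lemma}

\begin{proof}
a) Let $(v_i)$ be adapted. We may assume that all $u(v_i)$ are finite. If
$w_j=\sum_ic_{ij}v_i$, then $\ell(c_{ij})\le u(w_j)-u(v_i)$. Expanding the determinant gives
$\ell(\det(c_{ij}))\le\sum u(w_j)-\sum u(v_i)$.

b) Let $v=\sum c_jw_j\ne0$, where $(w_j)$ is a basis, and choose $i$ maximizing
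$\ell(c_i)+u'(w_i)$. Replacing $w_i$ by $v$ does not increase the bracket in \eqref{defdet}
for $u'$. So $\det u'$ can be computed from bases containing $v$. On such a basis the bracket
for $u$ is smaller by at least $u'(v)-u(v)$.

c) The sets $\{u\le s\}$ are subspaces and form a finite flag. A basis compatible with this
flag is adapted. Let $\bar u$ be the gauge on $V/V'$ given by the minimum of $u$ on each
class. Then
$$\dim\{u\le s\}=\dim(V'\cap\{u\le s\})+\dim\{\bar u\le s\}$$
for all $s$, whence $\det u=\det u|_{V'}+\det\bar u$. The same holds for $u'$, and
$|\bar u-\bar u'|\le C$.

d) On the $\kk$-span of the coordinates of $v$, the function $\ell$ is a gauge over $\kk$.
Take an adapted basis $(c_i)$ of this span and write $v=\sum c_iw_i$ with $w_i\in\kk^d$. Let
$(v_j)$ be adapted to $u$, and $w_i=\sum_jw_{ij}v_j$. Both sides of \eqref{base} equal
$\max\{\ell(c_i)+u(v_j):w_{ij}\ne0\}$.
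\end{proof}

Fix a free ultrafilter $\omega$ on the positive integers. ``Most $n$'' means all $n$ in some
set of $\omega$. For a complex sequence $c=(c_n)$ put
$\ell(c)=\lim_\omega n^{-1}\log|c_n|$. From now on, $K$ is the field of sequences with
$\ell(c)<\infty$, modulo those with $\ell(c)=-\infty$. It contains $\CC$ as the constant
sequences, and $\ell$ is trivial on $\CC$.

\begin{proposition}\label{WKB}
Let $A_n:\DD\to GL_d(\CC)$ be holomorphic, with $\|A_n^{\pm1}\|\le e^{Cn}$, and suppose that
$B_n=n^{-1}A_n'A_n^{-1}$ is locally uniformly bounded. Let $A(z)\in GL_d(K)$ be the class of
$(A_n(z))$, and put $h(v;z)=\ell(A(z)v)$ for $v\in K^d$. Then every $z_0$ outside a discrete
subset of $\DD$ has a neighborhood in which
\begin{equation}\label{flat}
h\Big(\sum_jc_jv_j;z\Big)=\max_j\,(\ell(c_j)+h_j(z)),\qquad c_j\in K,
\end{equation}
for a fixed basis $(v_j)$ of $K^d$ and harmonic functions $h_j$.
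\end{proposition}

\begin{proof}
By Montel's theorem, $B=\lim_\omega B_n$ exists locally uniformly. Discard the zeros of the
discriminant of the square-free part of its characteristic polynomial. Near any remaining
point $z_0$, the eigenvalues of $B$, listed with multiplicity, are holomorphic functions
$\xi_1,\dots,\xi_d$, any two of which are either identical or different at $z_0$. Put
$h_j(z)=\Re\int_{z_0}^z\xi_j$. Multiplying $A_n$ on the left by a constant matrix, we may
assume that $B(z_0)$ is block diagonal, with one block for each distinct eigenvalue.

\emph{The Riccati equation.} Take one block, say the first, with eigenvalue function $\xi$,
and split $B_n$ into four blocks $B_n^{ij}$ accordingly. The matrix $Y=\binom IPZ$ solves
$Y'=nB_nY$ if
\begin{equation}\label{Ric}
n^{-1}P'=B_n^{21}+B_n^{22}P-PB_n^{11}-PB_n^{12}P,\qquad Z'=n(B_n^{11}+B_n^{12}P)Z .
\end{equation}
(If there is only one block, $P$ is absent.) Write the first equation as
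$n^{-1}P'=\mathcal LP+\mathcal N_n(z,P)$, where
$\mathcal LP=B^{22}(z_0)P-PB^{11}(z_0)$. The eigenvalues $\tau$ of $\mathcal L$ are nonzero.
Let $\pi_\tau$ be its spectral projections.

Choose a closed convex polygon $G$ around $0$ with no side parallel to any of the lines
$\Re(\tau z)=0$, and put $G_r=z_0+rG$. Let $z_\tau$ be the vertex of $G_r$ at which
$\Re(\tau z)$ is largest. There is $c>0$, independent of $r$, such that
$\Re\tau(z-\zeta)\le-c|z-\zeta|$ whenever $z\in G_r$ and $\zeta\in[z_\tau,z]$. On this
segment, $\|e^{n(z-\zeta)\mathcal L}\pi_\tau\|\le Ce^{-cn|z-\zeta|/2}$. Hence the operator
$$
(\mathcal S_nf)(z)=\sum_\tau n\int_{z_\tau}^ze^{n(z-\zeta)\mathcal L}\pi_\tau f(\zeta)\,d\zeta
$$
is bounded, uniformly in $n$ and $r$, on the functions continuous in $G_r$ and holomorphic
inside. The function $P=\mathcal S_nf$ solves $n^{-1}P'=\mathcal LP+f$.

Given $\eta>0$, we have $\|B_n-B(z_0)\|\le\eta$ on $G_r$ for small $r$ and most $n$. Then
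both the size and the Lipschitz constant of $\mathcal N_n$ on $\|P\|\le1$ are $O(\eta)$. For
small $\eta$, the map $P\mapsto\mathcal S_n\mathcal N_n(\cdot,P)$ is a contraction. Its fixed
point $P_n=O(\eta)$ solves the first equation in \eqref{Ric}.

\emph{The growth of the solutions.} Let $P=\lim_\omega P_n$ in the interior of $G_r$. By
Cauchy's estimate $P_n'/n\to0$ there. So the graph of $P(z)$ is invariant under $B(z)$, and
$B(z)$ acts on it as $B^{11}+B^{12}P$. The eigenvalues of this matrix are eigenvalues of
$B(z)$ close to $\xi(z_0)$, so they all equal $\xi(z)$. Thus $B^{11}+B^{12}P-\xi$ is
nilpotent at every point.

A nilpotent matrix has arbitrarily small operator norm for a suitable norm on the space.
Given $\delta>0$, we can therefore cut $[z_0,z]$ into finitely many pieces on each of which
$\|B^{11}+B^{12}P-\xi\|<\delta$ for some fixed norm. Let $Z_n$ solve \eqref{Ric} with
$Z_n(z_0)=I$. By Gronwall's inequality, for most $n$,
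$$
\|Z_n(z)\|\le C_\delta\exp\Big(n\Re\int_{z_0}^z\xi+2n\delta|z-z_0|\Big).
$$

\emph{The basis.} Collect the columns of $Y$ for all the blocks. We obtain $d$ solutions
$y_{j,n}(z)=A_n(z)v_{j,n}$ whose matrix at $z_0$ is $I+O(\eta)$. The classes $v_j$ of
$(v_{j,n})$ form a basis of $K^d$, and $h(v_j;z)\le h_j(z)$. Liouville's formula gives
$$
\ell\big(\det(A(z)v_1,\dots,A(z)v_d)\big)=\Re\int_{z_0}^z\operatorname{tr}B=\sum_jh_j(z).
$$
Let $v=\sum c_jv_j$. Replacing $v_i$ by $v$ in this determinant and expanding, we get
$$\ell(c_i)+\sum_jh_j(z)\le h(v;z)+\sum_{j\ne i}h_j(z).$$
This is the inequality $\ge$ in \eqref{flat}. The opposite one follows from
$h(v_j;z)\le h_j(z)$.
\end{proof}

\section{Subharmonicity of the determinant}\label{Det}

Let $\kk$ be a countable field of characteristic zero with the trivial absolute value. A
\emph{subharmonic family} on a plane domain is a family of gauges $u(z)=u(\cdot\,;z)$ on
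$\kk^d$ such that $u(v;\cdot)$ is subharmonic for every $v$. We choose an embedding
$\kk\subset\CC\subset K$. By \eqref{base}, $u_K(v;\cdot)$ is then subharmonic for every
$v\in K^d$.

\begin{lemma}\label{Dir}
Let $\Sigma\subset\partial\DD$ be finite and nonempty, let $p_s$, $s\in\Sigma$, be finite
gauges on $\kk^d$, and let $L>0$. Put $p(\zeta)=\max_{s\in\Sigma}(p_s-L|\zeta-s|)$. If $u$ is
a subharmonic family near $\overline\DD$ and $u\le p$ on $\partial\DD$, then
$$
\det u(0)\le\frac1{2\pi}\int_{\partial\DD}\det p(\zeta)\,|d\zeta| .
$$
\end{lemma}

\begin{proof}
Take a basis $(v_j)$ adapted to $p_s$. Let $H_{n,s}$ be the Hermitian form on $\CC^d$ for
which it is orthogonal, with lengths $e^{np_s(v_j)}$. Apply Theorem \ref{Fact} to
$$
W_n(\zeta)=\sum_{s\in\Sigma}e^{-2nL|\zeta-s|}H_{n,s}.
$$
The factors $A_n$ satisfy $\|A_n^{\pm1}\|\le e^{Cn}$ by the maximum principle. Put
$h(v;z)=\ell(A(z)v)$ for $z\in\overline\DD$. By Lemma \ref{Gauge}, $h=p_K$ on $\partial\DD$
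and $\det h(z)=\ell(\det A(z))$. Since
$W_n(\zeta)\le e^{2nL|\zeta-\zeta'|}W_n(\zeta')$, we have
\begin{equation}\label{Lip}
\|A_n(\zeta)A_n(\zeta')^{-1}\|\le e^{nL|\zeta-\zeta'|},\qquad\zeta,\zeta'\in\partial\DD .
\end{equation}

We first check the hypothesis of Proposition \ref{WKB}. By \eqref{Lip} and the maximum
principle, $\|A_n(e^{i\vartheta}z)A_n(z)^{-1}\|\le e^{nL|\vartheta|}$ in $\DD$ for real
$\vartheta$. Letting $\vartheta\to0$ from both sides, we get
$|\Im(z\,e^\dagger B_n(z)e)|\le L$ for every unit vector $e$. The Borel--Carath\'eodory
inequality gives $|e^\dagger B_n(z)e|\le2L/(1-|z|)$, so that $\|B_n(z)\|\le4L/(1-|z|)$. By
Gronwall's inequality, $h(v;\cdot)$ is also continuous in $\DD$ for $v\neq0$.

Consider
$$
\Delta(z)=\sup_{v\in K^d\setminus\{0\}}\big(u_K(v;z)-h(v;z)\big).
$$
It is bounded above, because $u_K(v;z)\le\ell(v)+C$ and $h(v;z)\ge\ell(v)-C$. In a
neighborhood where \eqref{flat} holds, the ultrametric inequality gives
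$$
\Delta(z)=\max_j\big(u_K(v_j;z)-h_j(z)\big).
$$
Thus $\Delta$ is subharmonic outside a discrete set, and this set is removable.

Let $\zeta\in\partial\DD$, and let $\varpi_\zeta$ be the Poisson integral of
$|\cdot-\zeta|$. The function $\log\|A_n(\zeta)A_n(z)^{-1}\|$ is subharmonic in $z$, so by
\eqref{Lip} it is at most $nL\varpi_\zeta(z)$. Hence $h(z)\ge p(\zeta)_K-L\varpi_\zeta(z)$.
Upper semicontinuity, applied to the vectors of a basis adapted to $p(\zeta)$, gives
$u(z)\le p(\zeta)+o(1)$ as $z\to\zeta$. Therefore $\limsup_{z\to\zeta}\Delta(z)\le0$.

By the maximum principle, $u_K\le h$ outside the discrete set. The sub-mean inequality for
$u_K(v;\cdot)$ and the continuity of $h(v;\cdot)$ extend this to all of $\DD$. In particular
$\det u(0)\le\ell(\det A(0))$. Finally, the functions $n^{-1}\log|\det A_n|$ are harmonic. On
$\partial\DD$ they are uniformly Lipschitz by \eqref{Lip}, and they tend to $\det p$ along
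$\omega$. So $\ell(\det A(0))$ is the mean of $\det p$.
\end{proof}

\begin{proposition}\label{Const}
If $u$ is a subharmonic family, then $\det u$ is subharmonic.
\end{proposition}

\begin{proof}
As an infimum of upper semicontinuous functions, $\det u$ is upper semicontinuous. After an
affine change of variable, it suffices to prove the sub-mean inequality on $\partial\DD$ for
a family defined near $\overline\DD$. For $v\ne0$ and $\zeta\in\partial\DD$ put
$$
u^L(v;\zeta)=\sup_{s\in\partial\DD}\big(\max(u(v;s),-L)-L|\zeta-s|\big).
$$
These are finite gauges, $L$-Lipschitz in $\zeta$, and they decrease to $u(\zeta)$ as
$L\to\infty$. Hence $\det u^L$ decreases to $\det u$. Take a finite $L^{-2}$-dense set
$\Sigma\subset\partial\DD$ and $p_s=u^L(s)+2/L$. Then $u\le u^L\le p\le u^L+2/L$ on
$\partial\DD$. By Lemma \ref{Dir}, $\det u(0)$ is at most the mean of $\det u^L$ plus $2d/L$.
Let $L\to\infty$ and use monotone convergence.
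\end{proof}

We now allow exponential coefficients. Let $E\subset\CC$ be finite, and let $X$ be a connected
finite normal unramified covering of $\CC\setminus E$. Functions of $\lambda\in\CC$ are
lifted to $X$. Let $\kk$ be a countable field of meromorphic functions on $X$. Let $\Lambda$
be a finitely generated additive group of holomorphic functions on $X$ which
\emph{contains no nonzero constant}. We assume that $\kk$ and $\Lambda$ are invariant under
the deck transformations.

Let $\cR=\kk[\Lambda]$ be the group algebra, which is an integral domain, and let $\cQ$ be
its quotient field. For $c=\sum c_\phi[\phi]\in\cR$ and $z\in X$ put
$$
c_\ep=\sum c_\phi e^{\phi/\ep},\qquad \ell_z(c)=\max\{\Re\phi(z):c_\phi\ne0\}.
$$
Each $\ell_z$ is the logarithm of a non-Archimedean absolute value, trivial on $\kk$. Both
definitions extend to $\cQ$. Distinct elements of $\Lambda$ have distinct real parts almost
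everywhere. Since $\cQ$ is countable, for almost every $z$ we have
\begin{equation}\label{dom}
\ep\log|c_\ep(z)|\to\ell_z(c)\quad\text{for all }c\in\cQ .
\end{equation}
In the rest of this section, functions which agree almost everywhere are identified.

\begin{proposition}\label{Exp}
For almost every $z$ in a disk of $X$, let $u(z)$ be a gauge on $(\cQ^2,\ell_z)$. Suppose that
$u(v;\cdot)$ is subharmonic for every $v\in\cR^2$ and that $\det u$ is locally bounded below.
Then $\det u$ is subharmonic.
\end{proposition}

\begin{proof}
Identify $\Lambda$ with $\mathbb Z^r$. Let $\cR_j$ be the $\kk$-span of the $[\phi]$ with
$\phi\in[-j,j]^r$, and put $n_j=(2j+1)^r$ and $V_j=\cR_j^2$. An inequality between
subharmonic functions which holds almost everywhere holds everywhere. So $u|_{V_j}$ is a
subharmonic family over $\kk$, and
$$
D_j=n_j^{-1}\det u|_{V_j}
$$
is subharmonic by Proposition \ref{Const}. It is enough to show that $D_j$ is locally
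uniformly bounded and tends to $\det u$ almost everywhere.

Let $u_0(v)=\ell_z(v)$. By the symmetry of the cube, $\det u_0|_{V_j}=0$. On a compact set we
have $u(e_1),u(e_2)\le C$, hence $u\le u_0+C$. Given $v\ne0$, choose $e\in\{e_1,e_2\}$ with
$\ell_z(v\wedge e)=u_0(v)$. The basis $(v,e)$ is adapted to $u_0$, and
$\det u\le u(v)+u(e)-u_0(v)$. Enlarging $C$, we get $|u-u_0|\le C$, and so $|D_j|\le2C$.

Fix $z$ and $\eta>0$. Choose $v\in\cR^2\setminus\{0\}$ with
$u(v)-u_0(v)\le\inf(u-u_0)+\eta$, and take $e$ as above. Let $\tilde u$ be the gauge which
has $(v,e)$ as an adapted basis and agrees with $u$ at $v$ and $e$. We claim that
\begin{equation}\label{near}
\tilde u-\eta\le u\le\tilde u .
\end{equation}
The second inequality is the ultrametric one. Let $w=cv+c'e\neq0$. If
$\ell_z(c')+u(e)>\ell_z(c)+u(v)$, then $u(w)=\tilde u(w)$. Otherwise
$$
\tilde u(w)=\ell_z(c)+u(v)\le u_0(w)+\inf(u-u_0)+\eta\le u(w)+\eta .
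$$
This proves \eqref{near}.

Let $v\in V_{j_0}$, and put $V'=\cR_{j-j_0}v+\cR_{j-j_0}e\subset V_j$. The vectors $[\phi]v$,
$[\phi]e$ form a $\kk$-basis of $V'$ which is adapted both to $\tilde u$ and to $u_0$. Hence
$$
\det\tilde u|_{V'}-\det u_0|_{V'}=n_{j-j_0}\big(u(v)-u_0(v)+u(e)\big)=n_{j-j_0}\det\tilde u .
$$
The codimension of $V'$ is $2(n_j-n_{j-j_0})=o(n_j)$. By item c) of Lemma \ref{Gauge},
$n_j^{-1}\det\tilde u|_{V_j}\to\det\tilde u$. Together with \eqref{near}, this gives
$\limsup_j|D_j-\det u|\le4\eta$.
\end{proof}

Let now $F_\ep(\lambda)$ be entire $2\times2$ matrices, where $\ep$ runs over a set
accumulating at $0$. We make three hypotheses.

\begin{itemize}
\item[(H1)] As $\ep\to0$, $\ep\log\|F_\ep\|$ is locally uniformly bounded above, and
$\ep\log|\det F_\ep|$ tends in $L^1_{\rm loc}(\CC)$ to a continuous function $D$.
\item[(H2)] $X$ is covered by disks, each provided with a matrix $g\in GL_2(\cQ)$ such that
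$F_\ep g_\ep$ is holomorphic and invertible in the disk for all small $\ep$.
\item[(H3)] For each of the half-planes $\pm\Im\lambda>0$ there are a basis $v_1,v_2$ of
$\cQ^2$ and functions $b_1,b_2$ such that, almost everywhere over this half-plane,
$$
\limsup_{\ep\to0}\ep\log|F_\ep v_{j,\ep}|\le b_j,\qquad j=1,2,
$$
and $b_1+b_2-\ell_z(v_1\wedge v_2)-D$ tends to $0$ as $\lambda\to\infty$.
\end{itemize}

The obstacle problem is the following. Let $\cU$ be the set of families $u(z)$ of gauges on
$(\cQ^2,\ell_z)$, defined for almost every $z\in X$, such that:
\begin{itemize}
\item[i)] $u(v\circ\gamma;z)=u(v;\gamma z)$ for every deck transformation $\gamma$;
\item[ii)] in each disk of (H2), $u(gv;\cdot)$ is subharmonic for all $v\in\cR^2$;
\item[iii)] $u(e_1)$ and $u(e_2)$ are bounded above near $E$, and $u(v_j)\le b_j$ over each
half-plane.
\end{itemize}

\begin{proposition}\label{Crit}
Under \textup{(H1)--(H3)}, the set $\cU$ has a largest element $u$. It is finite, and
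$\ep\log|F_\ep v_\ep|\to u(v;\cdot)$ locally in measure on $X$ for every nonzero $v\in\cQ^2$.
\end{proposition}

\begin{proof}
Take any sequence $\ep\to0$. For $v\in\cR^2$, the poles of the coefficients of $v$ can be
cleared locally by a holomorphic factor independent of $\ep$, which does not affect the limit
of $\ep\log|F_\ep v_\ep|$. Theorem \ref{Comp}, the diagonal process and \eqref{dom} therefore
give a subsequence along which, for almost every $z$,
$$
u(v;z)=\lim\ep\log|F_\ep v_\ep(z)|
$$
exists for all $v\in\cQ^2$, and $\ep\log|\det F_\ep|\to D$. Each $u(z)$ is a gauge, and i)
and iii) hold. Hadamard's inequality gives $u(v)+u(w)\ge D+\ell_z(v\wedge w)$, that is,
\begin{equation}\label{Had}
\det u\ge D .
\end{equation}

Consider a disk of (H2), and put $Y_\ep=F_\ep g_\ep$. Locally, $g_\ep=g'_\ep/c_\ep$, where
$c_\ep$ and the entries of $g'_\ep$ are exponential sums with holomorphic coefficients. By
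\eqref{dom} and Theorem \ref{Comp}, $\ep\log|c_\ep|$ is bounded in $L^1_{\rm loc}$. Since
$\ep\log\|Y_\ep\|\le C-\ep\log|c_\ep|$ and the left side is subharmonic, it is locally
uniformly bounded above. Theorem \ref{Comp} now gives ii), so $u\in\cU$. Also, the harmonic
functions $\ep\log|\det Y_\ep|$ converge in $L^1_{\rm loc}$, and so their limit
$H=D+\ell_z(\det g)$ is harmonic.

Let $u'\in\cU$ be arbitrary and put $u''=\max(u,u')$. Then $u''\in\cU$, and $\det u''\ge D$ by
\eqref{Had}. In each disk,
$$
\det u''-D=\det(u''\circ g)-H ,
$$
and this is subharmonic by Proposition \ref{Exp}. By i), it defines a subharmonic function on
$\CC\setminus E$. It is at most $u''(e_1)+u''(e_2)-D$, so it is bounded above near $E$ and
extends to $\CC$. It is also at most $b_1+b_2-\ell_z(v_1\wedge v_2)-D$, which tends to $0$ at
infinity. Being nonnegative, it vanishes identically.

Thus $D\le\det u\le\det u''=D$, and item b) of Lemma \ref{Gauge} gives $u''=u$, that is,
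$u'\le u$. Every subsequential limit is therefore the largest element of $\cU$. In particular
it does not depend on the subsequence.
\end{proof}

\section{The semiclassical limit}\label{Lim}

For a solution $\psi_\ep$ of Schwartz class and $y=\Im\lambda>0$, put
$$
w_\ep^\pm(x,t;\lambda)=\ep\log|\mu^\pm|,\qquad\alpha_\ep(\lambda)=\ep\log|a(\lambda)|,\qquad
M_\ep=\|\psi_\ep(\cdot,t)\|_{L^2}^2 ,
$$
where $|\cdot|$ is the Euclidean norm. For a function $w$ on $\CC_+$ define
$$
I_R(w)=-\frac4{\pi R}\int_R^{2R}\!\!\int_0^\pi w(re^{i\vartheta})\sin\vartheta\;d\vartheta\,r\,dr .
$$
The functional $I_R$ is linear and reverses inequalities. If
$w=-cy/(2|\lambda|^2)+O(|\lambda|^{-2})$, then $I_R(w)\to c$ as $R\to\infty$.

\begin{lemma}\label{Jost}
\begin{itemize}
\item[a)] $\alpha_\ep\le w^\pm_\ep\le0$. The function $w^-_\ep$ is nonincreasing in $x$, and
$w^+_\ep$ is nondecreasing in $x$.
\item[b)] For $\delta>0$,
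$w^-_\ep(x+\delta,t)+w^+_\ep(x,t)\le\max(\alpha_\ep+\ep\log3,\,-\delta y)$.
\item[c)] $\int_\RR|\partial_tw^-_\ep|\,dx\le2|\lambda||\alpha_\ep|+(2yM_\ep|\alpha_\ep|)^{1/2}$.
\item[d)] As $R\to\infty$, $I_R(w^-_\ep)$ increases to $m_\ep$, and $I_R(w^+_\ep)$ increases to
$M_\ep-m_\ep$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\tau_-=|\mu_2^-|/|\mu^-|$ and $\tau_+=|\mu_1^+|/|\mu^+|$, where subscripts denote
components. The off-diagonal part of $U$ and the last matrix term in \eqref{Lax} are
skew-Hermitian. Hence
\begin{equation}\label{der}
\partial_xw^\pm_\ep=\pm2y\tau_\pm^2,\qquad
|\partial_tw^-_\ep|\le4|\lambda|y\tau_-^2+2y|\psi_\ep|\tau_- .
\end{equation}

a) This follows from \eqref{der}, the normalization of $\mu^\pm$, and
$|a|\le|\mu^-||\mu^+|$.

b) Suppose that $\tau_-^2+\tau_+^2\le\frac12$ at some point of $[x,x+\delta]$. At that point
$$|a|\ge\big(2^{-1/2}-\tfrac14\big)|\mu^-||\mu^+|\ge\tfrac13|\mu^-||\mu^+| ,$$
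and the monotonicity in a) gives the bound $\alpha_\ep+\ep\log3$. If there is no such point,
integrating \eqref{der} over $[x,x+\delta]$ gives the bound $-\delta y$.

c) By a) and \eqref{der}, $\int2y\tau_-^2dx\le|\alpha_\ep|$. Integrate the second relation in
\eqref{der} and apply the Cauchy--Schwarz inequality.

d) The function $w=w^\pm_\ep$ is subharmonic and smooth up to $\RR$, where it vanishes by
\eqref{der}. Put $f(r)=r\int_0^\pi w(re^{i\vartheta})\sin\vartheta\,d\vartheta$. Two
integrations by parts give $(f'/r)'=\int_0^\pi(\nabla^2w)\sin\vartheta\,d\vartheta\ge0$.
Since $f\le0$, it follows that $f'\le0$. So $I_R(w)$, which is the mean of $-4f/\pi$ over
$[R,2R]$, increases with $R$. For fixed $\ep,x,t$, the standard expansions
$$
\mu^-=e_1+\frac1{2i\lambda}\binom{m_\ep/\ep}{\bar\psi_\ep}+O(\lambda^{-2}),\qquad
\mu^+=e_2+\frac1{2i\lambda}\binom{\psi_\ep}{(M_\ep-m_\ep)/\ep}+O(\lambda^{-2})
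$$
hold uniformly in the closed half-plane, and they give the limits.
\end{proof}

In the next two lemmas we establish the following property.
\begin{itemize}
\item[(J)] $M_\ep$ tends to a number $M$. The function $\alpha_\ep$ and, for every $(x,t)$,
the function $w^-_\ep(x,t;\cdot)$ converge in $L^1$ on bounded subsets of $\CC_+$. The limits
satisfy
$$
\alpha(\lambda)=-\frac{My}{2|\lambda|^2}+O(|\lambda|^{-2}),\qquad w^-=u(e_1)-b_1,
$$
where $u$ is the largest element of $\cU$ for the data given in the proof.
\end{itemize}
In both proofs the matrix $F_\ep$ satisfies
\begin{equation}\label{sym}
F_\ep=\sigma F_\ep^*\sigma^{-1},
\end{equation}
and $(x,t)$ enters the obstacle problem only through $b_1$ and $b_2$. By Theorem \ref{Comp},
the convergence in measure of $\ep\log|F_\ep e_1|$ given by Proposition \ref{Crit} implies its
convergence in $L^1_{\rm loc}(\CC)$.

\begin{lemma}\label{Sol}
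Families of type \textup{(S)} have property \textup{(J)}.
\end{lemma}

\begin{proof}
Put $\Pi_\ep=\prod_k(\lambda+is_k)$. For a reflectionless solution, $a=\Pi^*_\ep/\Pi_\ep$ and
$M_\ep=4\ep\sum s_k$. The matrix $F_\ep=\Pi_\ep\cdot(\Psi^-,\Psi^+)$ is entire, satisfies
\eqref{sym}, and has determinant $\prod_k(\lambda^2+s_k^2)$, see \cite{FT}. The measures
$\ep\sum\delta_{s_k}$ tend to $dS$ on $[0,s_*]$. Hence $M=4\int s\,dS$, and
$$
D=\int\log|\lambda^2+s^2|\,dS(s),\qquad
\alpha=\int\log\Big|\frac{\lambda-is}{\lambda+is}\Big|\,dS(s).
$$
The function $D$ is continuous, and $\alpha$ has the required expansion.

Take $E=\{0,\pm is_*\}$, $X=\CC\setminus E$ and $\kk=\mathbb Q(i)$. Put
$\phi(\lambda)=\pi iS(-i\lambda)$ and $\chi(\lambda)=\Xi(-i\lambda)$, and let $\Lambda$ be
generated by $\phi,\chi,\phi^*,\chi^*$. All its elements vanish at $0$, so it contains no
nonzero constant.

By item a) of Lemma \ref{Jost} and \eqref{sym}, (H1) and (H3) hold with $v_j=e_j$ and
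$$
b_1=\Omega+\Im\theta,\qquad b_2=\Omega-\Im\theta,\qquad
\Omega=\int\log\big|\Re\lambda+i(|\Im\lambda|+s)\big|\,dS(s).
$$
Indeed, $b_1+b_2-D$ equals $-\alpha$ in $\CC_+$ and is symmetric about $\RR$.

It remains to check (H2). Away from the segment $[-is_*,is_*]$ take $g=I$. Near a point
$is_0$ with $0<s_0<s_*$, let $g$ have the columns
$$
\frac{e_1-i[\phi+\chi]\,e_2}{1+[2\phi]},\qquad e_2 .
$$
Since $S$ is univalent near $s_0$ and real on $\RR$, the zeros of $1+e^{2\phi/\ep}$ in a small
fixed disk about $is_0$ are simple and are exactly the points $is_k$ of that disk. At such a
point $ie^{(\phi+\chi)/\ep}=(-1)^ke^{\Xi(s_k)/\ep}$. By \eqref{gammak}, $F_\ep g_\ep$ is
holomorphic in the disk, and its determinant $\det F_\ep/(1+e^{2\phi/\ep})$ has no zeros
there. Near $-is_0$ use $\sigma g^*\sigma^{-1}$.

Proposition \ref{Crit} applies, and
$w^-_\ep=\ep\log|F_\ep e_1|-\ep\log|\Pi_\ep|-\Im\theta$ tends to $u(e_1)-b_1$.
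\end{proof}

\begin{lemma}\label{Step}
Let $\psi_\ep$ be of type \textup{(P)}. There is a family $\tilde\psi_\ep$ of solutions of
Schwartz class with property \textup{(J)} such that
$\|\tilde\psi_\ep(\cdot,t)-\psi_\ep(\cdot,t)\|_{L^2}\le\ep$ for $|t|\le1/\ep$.
\end{lemma}

\begin{proof}
Put $d_j=x_j-x_{j-1}$ and
$$
U_j=\begin{pmatrix}-i(\lambda+\kappa_j/2)&\beta_j\\-\bar\beta_j&i(\lambda+\kappa_j/2)\end{pmatrix},
\qquad\nu_j=\sqrt{(\lambda+\kappa_j/2)^2+|\beta_j|^2},\qquad
\pi_j=\frac12\Big(I+\frac{iU_j}{\nu_j}\Big),
$$
starting from the branches $\nu_j\sim\lambda$ at infinity. Let $E$ be the set of branch points
of the $\nu_j$, and $X$ their common Riemann surface over $\CC\setminus E$. Let $\kk$ be
generated over $\mathbb Q$ by $i,\lambda,\kappa_j,\beta_j,\bar\beta_j,\nu_j$, and let
$\Lambda$ be generated by the $id_j\nu_j$. Each $\nu_j$ is either $\lambda$ or the square root
of a monic quadratic with simple zeros. So the distinct $\nu_j$ and the constant $1$ are
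linearly independent over $\CC$, and $\Lambda$ contains no nonzero constant.

The matrix
$$
\cT=\cT_J\cdots\cT_1,\qquad\cT_j=\pi_j[-id_j\nu_j]+(I-\pi_j)[id_j\nu_j],
$$
has entries in $\cR$ and determinant $1$, and it is invariant under the deck transformations.
We have $\cT_{j,\ep}=\exp(d_jU_j/\ep)$. At $t=0$, the transfer matrix of $\ep\Psi_x=U\Psi$
from $0$ to $x_J$ is therefore
$\operatorname{diag}(e^{i\Phi(x_J)/2\ep},e^{-i\Phi(x_J)/2\ep})\,\cT_\ep$.

For each $\ep$ choose $\tilde\psi_\ep(\cdot,0)\in C_c^\infty(0,x_J)$ so close to
$\psi_\ep(\cdot,0)$ in $L^2$ that the stated estimate holds, and that the transfer matrix
changes by at most $e^{-1/\ep^2}$ for $|\lambda|\le1/\ep$. This is possible by the continuity
of the $L^2$ flow \cite{Tsu} and Gronwall's inequality. From now on the Jost solutions are
those of $\tilde\psi_\ep$. Clearly $M_\ep\to M=\sum d_j|\beta_j|^2$. Let $F_\ep$ be the value
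at $(x,t)$ of the matrix solution of \eqref{Lax} which equals $I$ at $(0,0)$. It is entire,
has determinant $1$, and satisfies \eqref{sym}. So $D=0$, and (H2) holds with $g=I$.

At $(x,t)=(0,0)$ we have $\Psi^-=e_1$ and
\begin{equation}\label{Weyl}
\Psi^+=e^{i(\lambda x_J+\Phi(x_J)/2)/\ep}\,\cT_\ep^{-1}e_2+O(e^{C/\ep-1/\ep^2}),
\end{equation}
locally uniformly in $\lambda\in\CC$. The entry $(\cT^{-1})_{22}$ is the upper left entry
$T$ of $\cT$. For large $\lambda\in\CC_+$ we have $\Im\nu_j>0$, so the exponent of largest
real part in $T$ is $-i\sum d_j\nu_j$. Its coefficient is the upper left entry of
$\pi_J\cdots\pi_1$, which tends to $1$ at infinity. In particular $T\ne0$. By \eqref{Weyl},
\eqref{dom} and Theorem \ref{Comp}, $\alpha_\ep$ tends to $\alpha=\ell_z(T)-x_Jy$ in
$L^1_{\rm loc}(\CC)$. For large $\lambda\in\CC_+$,
$$
\alpha=\sum_jd_j(\Im\nu_j-y)=-\frac{My}{2|\lambda|^2}+O(|\lambda|^{-2}).
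$$

In $\CC_+$, $F_\ep$ is the product of the matrix $(\Psi^-,\Psi^+)$ at $(x,t)$ and the inverse
of its value at $(0,0)$. Item a) of Lemma \ref{Jost} gives
$\ep\log\|F_\ep\|\le\ep\log2+|\Im\theta|-\alpha_\ep$. By \eqref{sym} and the sub-mean
inequality, $\ep\log\|F_\ep\|$ is locally uniformly bounded above in $\CC$. This is (H1).

By \eqref{Weyl} and item a) of Lemma \ref{Jost}, (H3) holds over $\CC_+$ with
$$
v_1=e_1,\quad v_2=\cT^{-1}e_2,\qquad b_1=\Im\theta,\quad b_2=-\Im\theta+x_Jy ,
$$
since $b_1+b_2-\ell_z(v_1\wedge v_2)=-\alpha$. Over the lower half-plane it holds, by
\eqref{sym}, with $v_1=\cT^{-1}e_1$, $v_2=e_2$, $b_1=\Im\theta+x_J|y|$ and $b_2=-\Im\theta$.
Proposition \ref{Crit} applies, and $w^-_\ep=\ep\log|F_\ep e_1|-\Im\theta$ tends to
$u(e_1)-b_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
By Lemmas \ref{Sol} and \ref{Step}, we may assume that the solutions are of Schwartz class
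and have property (J). Put
$$
q_{\ep,R}(x,t)=I_R\big(w^-_\ep(x,t;\cdot)\big).
$$
This function is nondecreasing in $x$ and in $R$, and lies between $0$ and $M_\ep$. Fix
$\delta>0$. Items d) and b) of Lemma \ref{Jost} give
\begin{equation}\label{squeeze}
q_{\ep,R}(x,t)\le m_\ep(x,t)\le M_\ep-I_R\big(w^+_\ep(x,t;\cdot)\big)
\le q_{\ep,R}(x+\delta,t)+\eta_{\ep,R},
\end{equation}
where
$$\eta_{\ep,R}=M_\ep-I_R\big(\max(\alpha_\ep+\ep\log3,-\delta y)\big)$$
does not depend on $(x,t)$. By (J), $\eta_{\ep,R}$ tends to
$\eta_R=M-I_R(\max(\alpha,-\delta y))$ as $\ep\to0$. For large $\lambda$ we have
$\max(\alpha,-\delta y)=\alpha+O(|\lambda|^{-2})$, so $\eta_R\to0$ as $R\to\infty$.
Integrating \eqref{squeeze} over an interval $[-x_*,x_*]$, we obtain
\begin{equation}\label{unif}
\sup_{t}\|m_\ep(\cdot,t)-q_{\ep,R}(\cdot,t)\|_{L^1(-x_*,x_*)}\le\delta M_\ep+2x_*\eta_{\ep,R}.
\end{equation}

For fixed $R$, property (J) shows that $q_{\ep,R}$ tends to $q_R=I_R(w^-)$ at every point
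$(x,t)$. By item c) of Lemma \ref{Jost} and (J), for small $\ep$,
\begin{equation}\label{time}
\|q_{\ep,R}(\cdot,t)-q_{\ep,R}(\cdot,t')\|_{L^1(\RR)}\le C_R|t-t'| .
\end{equation}
Hence $q_{\ep,R}\to q_R$ in $L^1_{\rm loc}(\RR_x)$, locally uniformly in $t$. In \eqref{unif}
let first $\ep\to0$, then $R\to\infty$, and then $\delta\to0$. It follows that $m_\ep$
converges in the same sense. Its limit is continuous in $t$ and, for every $t$ and almost
every $x$, equals
\begin{equation}\label{formula}
m(x,t)=\lim_{R\to\infty}I_R\big(u(e_1)-b_1\big),
\end{equation}
where $u$ is the largest element of $\cU$ at the point $(x,t)$. This proves the convergence
and c). Item a) follows by differentiation, since the masses $M_\ep$ are bounded.

By \eqref{time} and Fatou's lemma, the monotone functions $q_R(\cdot,t)$ and $q_R(\cdot,0)$
have an integrable difference. So they have the same limits at $\pm\infty$. By
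\eqref{squeeze}, $0\le m(\pm\infty,t)-q_R(\pm\infty,t)\le\eta_R$. Letting $R\to\infty$, we get
$m(\pm\infty,t)=m(\pm\infty,0)$, which is b).
\end{proof}

\section{Applications}\label{App}

\subsection{The Satsuma--Yajima solution}

For $\ep=1/N$ the potential $\sech x$ is reflectionless. Its eigenvalues are
$i(k-\frac12)/N$, $1\le k\le N$, and the ratios of $\Psi^-$ to $\Psi^+$ at these points are
alternately $1$ and $-1$, see \cite{SY,KMM,LM}. Replacing $\psi$ by $-\psi$ changes the sign
of all the ratios. Up to sign, this is therefore the family (S) with $S(s)=s$, $s_*=1$ and
$\Xi=0$.

\begin{corollary}
Let $\psi_{1/N}$ solve \eqref{NLS} with $\ep=1/N$ and initial value $\sech x$. There is a
weakly continuous family $(\rho_t)_{t\in\RR}$ of positive measures of mass $2$, with
$\rho_0=\sech^2x\,dx$, such that
$$
\int f(x)|\psi_{1/N}(x,t)|^2dx\to\int f\,d\rho_t
$$
for every $t\in\RR$ and every bounded continuous $f$.
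\end{corollary}

Bounded test functions are allowed because, by item b) of Theorem \ref{Main}, no mass is lost
in the limit.

\subsection{The square barrier}

The case $J=1$, $\kappa_1=0$ of (P) is the problem of \cite{JM,EKT}.

\begin{corollary}
Let $\psi_\ep$ solve \eqref{NLS} with initial value $\beta\,\mathbf 1_{[0,x_1]}$. For every
$t\in\RR$, the measures $|\psi_\ep(x,t)|^2dx$ converge weakly, as $\ep\to0$ through all
positive values, to a measure of mass $|\beta|^2x_1$ which depends weakly continuously on $t$.
\end{corollary}

The same holds for every compactly supported step function, so for a set of initial data
which is dense in $L^2(\RR)$.

\subsection{The even flows of the focusing hierarchy}

The $j$th flow of the hierarchy multiplies the constants in \eqref{gammak} by
$\exp(c_jt_js_k^j/\ep)$, where $c_j$ is a fixed constant and $j\ge1$. This only adds to $\Xi$
a polynomial vanishing at $0$. So for families of type (S) the density has a weak limit at
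every value of finitely many of the times $t_j$. For these ensembles, this supplies the even
flows, which lie outside the scope of \cite{EJLM}.

\section{Concluding remarks}

The proof never locates a contour or counts bands, and for this reason the caustics play no
role in it. For the same reason it gives less than the steepest descent method gives where
that method applies. We have not shown that $\rho_t$ has a density, or that the solution is
locally close to a finite-gap wave. We also need the scattering data to be built from
exponentials whose exponents continue to the whole plane outside a finite set, so general
analytic initial data are not covered.

The absence of constants in $\Lambda$ was used in \eqref{dom}. It is the reason for the
restriction $\ep=1/N$ in the case of $\sech x$. For other values of $\ep$, the reflection
coefficient contains the factor $\sin(\pi/\ep)$, which can have any exponential order of
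smallness. We close with two questions.

\begin{problem}
Is the largest element of $\cU$ described, at every $(x,t)$, by a hyperelliptic curve of
finite genus?
\end{problem}

\begin{problem}
For the initial value $\sech x$, does $|\psi_\ep|^2$ have the same weak limit at all times
when $\ep\to0$ without restriction?
\end{problem}

\end{document}
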